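\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P^{\rm WP}_g}
\newcommand{\EW}{\mathbb E^{\rm WP}_g}
\newcommand{\Mg}{\mathcal M_g}
\newcommand{\GOE}{\Sigma^2_{\rm GOE}(f)}
\newcommand{\K}{\mathcal K}
\newcommand{\TT}{\mathcal T}
\newcommand{\DD}{\mathcal D}
\newcommand{\Er}{\mathcal E}
\newcommand{\sG}{\mathsf G}
\newcommand{\sg}{\mathsf g}
\newcommand{\se}{\mathsf e}
\newcommand{\sr}{\mathsf r}
\newcommand{\sd}{\mathsf d}
\newcommand{\lap}{\lessapprox}
\newcommand{\HS}{{\rm HS}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Rem}{Rem}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

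\begin{document}
\title[GOE fluctuations at all mesoscopic scales]{GOE fluctuations on the moduli space of surfaces at all mesoscopic scales}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count the Laplace eigenvalues of a Weil-Petersson random surface of genus $g$, with a smooth weight, in a window of width $1/L$ about a fixed frequency. Rudnick found the GOE variance by sending first $g$ and then $L$ to infinity. We prove that the count is asymptotically Gaussian, with the GOE variance, whenever $L\to\infty$ and $L=o(g)$. This range is optimal. For $L$ up to a power of $g$ we also obtain Rudnick's formula for the variance, with the same error term. The main tool is Brownian motion on moduli space.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Motivation}
Bohigas, Giannoni and Schmit \cite{BGS} conjectured that the spectrum of a typical chaotic system with time reversal symmetry fluctuates like that of the Gaussian Orthogonal Ensemble (GOE). Rudnick \cite{R} tested this on a compact hyperbolic surface $X$ drawn from the moduli space $\Mg$ with the Weil-Petersson probability measure $\PP$. Write the Laplace eigenvalues of $X$ as $\lambda_j=1/4+r_j^2$. Fix $\tau>0$ and a real even function $f(y)=\int\widehat f(x)e^{ixy}dx$, with $\widehat f$ smooth and supported in $[-1,1]$, and put
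\[
N_{f,L,\tau}=\sum_j f(L(r_j-\tau))+f(L(r_j+\tau)),\qquad \GOE=2\int_\R|x|\widehat f(x)^2dx .
\]
His theorem is that
\begin{equation}\label{Rud}
\lim_{g\to\infty}\Var N_{f,L,\tau}=\GOE+O\Big(\frac{\log L}{L^2}\Big).
\end{equation}

The window contains about $g/L$ levels, and in \eqref{Rud} its width is fixed while $g$ grows. For random matrices, the GOE law holds for shrinking windows as soon as the number of levels in them tends to infinity; see \cite{HK} for windows containing any power of the dimension. Our aim is to reach this whole range for surfaces.

\subsection{Our results}
An eigenvalue below $1/4$ is far from the window, but it enters $N_{f,L,\tau}$ with a weight which may be exponentially large in $L$. To remove such terms, fix a real $\psi\in C_c^\infty(0,\infty)$ equal to $1$ near $\tau$. Take $r_j>0$ when $\lambda_j>1/4$, and set
\begin{gather*}
N^\psi=\sum_{\lambda_j>1/4}\psi(r_j)f(L(r_j-\tau)),\\
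\bar N^\psi=2(g-1)\int_0^\infty\psi(r)f(L(r-\tau))\,r\tanh(\pi r)\,dr .
\end{gather*}

\begin{thm}\label{main}
Let $L=L(g)\to\infty$ with $L=o(g)$. Then as $g\to\infty$, the distribution of $N^\psi-\bar N^\psi$ under $\PP$ converges to the centered Gaussian with variance $\GOE$. In particular, there are sets $\mathcal A_g\subset\Mg$ with $\PP(\mathcal A_g)\to1$ such that
\[
\lim_{g\to\infty}\Var(N^\psi\mid\mathcal A_g)=\GOE .
\]
\end{thm}

The last assertion follows from the first on taking $\mathcal A_g=\{|N^\psi-\bar N^\psi|\le K_g\}$ with $K_g\to\infty$ slowly. The range of $L$ cannot be enlarged: if $L\gg g$, $f\not\equiv0$ and $f,\psi\geq0$, then $N^\psi-\bar N^\psi$ is bounded below, so it cannot have this Gaussian limit.

For wider windows no exceptional set is needed.

\begin{thm}\label{var}
There are absolute constants $c,C>0$ with the following properties.

i) Uniformly for $2\le L\le g^c$,
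\[
\Var N^\psi=\GOE+O\Big(\frac{\log L}{L^2}\Big).
\]

ii) For all $L\ge2$,
\[
\Var N_{f,L,\tau}=\GOE+O\Big(\frac{\log L}{L^2}+\frac{L^Ce^L}{g}\Big).
\]
\end{thm}

Part (ii) contains \eqref{Rud}, and allows $L\le(1-\epsilon)\log g$ for the original statistic. We do not prove that the exceptional set can be dropped when $L>g^c$. Nor do we treat the microscopic scale $L\asymp g$.

\subsection{About the proof}
For $L\le g^c$ we combine Selberg's trace formula with the polynomial method (\S\ref{sec:poly}). This proves Theorem~\ref{var}, and it gives estimates for the resolvent at a distance $g^{-c}$ from the spectrum.

To go further we let the surface perform Brownian motion for the Weil-Petersson metric (\S\ref{sec:BM}), which does not change its distribution. The Laplacian is then perturbed by a noise with exponentially decaying correlations. The main part of the It\^o drift of the resolvent is computed on the hyperbolic plane, and it can be cancelled by moving the spectral parameter toward the real axis. In this way estimates at a distance $g^{-c}$ are carried down to a distance $1/L$.

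The noise is local, whereas that of Dyson's Brownian motion is mean-field. We compensate with a mixing estimate, deduced from the spectral gap. It shows that a pair of resolvents acts on local operators essentially as an operator of rank one. This closes the estimates (\S\ref{sec:law}) and lets us evaluate the quadratic variation of the linear statistic (\S\ref{sec:pair}). The martingale central limit theorem then gives Theorem~\ref{main} (\S\ref{sec:end}). Two pairings contribute to the quadratic variation, because the resolvent kernel is symmetric, and this produces the factor $2$ in $\GOE$.

\subsection{Related work}
In the iterated limit, Rudnick and Wigman proved a central limit theorem \cite{RW1} and an almost sure version of \eqref{Rud} \cite{RW2}. Marklof and Monk \cite{MM} treated other symmetry classes, and Naud \cite{Naud} and Maoz \cite{Maoz} treated random covers.

The polynomial method comes from \cite{CGTV,MPV}, and Hide, Macera and Thomas \cite{HMT} brought it to the Weil-Petersson model. The closest work to \S\ref{sec:poly} is that of Kim and Tao \cite{KT}. They use fourth powers of pre-trace sums, restricted to the thick part, to obtain polynomial bounds for eigenfunctions and for the Weyl law on random covers. They also remark that the method permits windows shrinking like a power of the degree, and they announce a Weil-Petersson version of their bounds. So \S\ref{sec:poly} follows known lines; the new part is the passage from $L\le g^c$ to $L=o(g)$.

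Following the resolvent along characteristics is a standard device for random matrices \cite{HL,SW}. Following its squared modulus as well is an idea from the theory of band matrices \cite{DY,YY}. Our mixing estimate adapts the quantum ergodicity argument of Le Masson and Sahlsten \cite{LMS}.

\section{Background}\label{sec:back}

We write $X=\Gamma\backslash\HH$, and $|Y|$ for the area of $Y$. The Laplacian $\Delta$ is nonnegative. Implied constants may depend on $f,\psi,\tau$ and on the fixed parameters $s,\delta,\epsilon,m$ below. A constant $C$ in an exponent of $g,q,K,\eta,\zeta$ or $T$ is absolute.

\subsection{Volumes}
Let $V_{g,b}(\mathbf x)$ be the Weil-Petersson volume for $b$ boundary components of lengths $\mathbf x$, and let $|\mathbf x|=\sum x_i$. By \cite{Mir13,MZ}, for $b\geq 1$ and $j=2g-2+b$,
\begin{equation}\label{crude}
V_{g,b}(\mathbf x)\le C^be^{|\mathbf x|/2}(4\pi^2)^jj!,\qquad V_g\gg g^{-C}(4\pi^2)^{2g-2}(2g-2)!.
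\end{equation}
We also need \cite[Theorem 4.2, Lemma 4.18]{HMT}, in the form recorded in \cite[Theorems 2.5, 2.6]{H+}. For $K\geq2$, $b,|\mathbf x|\le 2K$ and $g\ge K^C$, each of
\[
\frac{V_{g,b}(\mathbf x)}{V_{g,b}},\qquad\frac{V_{g-1,b+2}}{V_{g,b}},\qquad\frac{4\pi^2(2g-2+b)V_{g,b}}{V_{g,b+1}}
\]
is a polynomial of degree $K$ in $1/g$, up to an error $K^{CK}g^{-K-1}$. The constant terms are $\prod\frac{\sinh(x_i/2)}{x_i/2}$, $1$ and $1$. The $j$-th coefficient is at most $K^{Cj}$, times $e^{|\mathbf x|/2}$ in the first case.

Multiply these expansions, passing from $(g-a,b)$ to $(g-a,2a)$ and then to $(g,0)$. For $a,|\mathbf x|\le K$, $b\le2a$ and $g\ge K^C$ this gives
\begin{equation}\label{exp}
\frac{V_{g-a,b}(\mathbf x)}{V_g}=\sum_{j=0}^K\frac{\alpha^{a,b}_j(\mathbf x)}{g^j}+O\Big(\frac{K^{CK}}{g^{K+1}}\Big).
\end{equation}
Here $\alpha_0^{a,b}=\prod\frac{\sinh(x_i/2)}{x_i/2}$ if $b=2a$, and $\alpha_0^{a,b}=0$ otherwise.

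\subsection{The spectral gap}
For small $s>0$ let $\mathcal G_s$ be the set of surfaces with $\sys X\ge s$ and $\lambda_1\ge s$. By \cite[\S4]{Mir13}, $\PP(\sys X<s)\ll s^2$ and $\PP(\mathcal G_s)\ge1-O(s^2)-o(1)$.

Let $X\in\mathcal G_s$ and $o\in\HH$. Nevo's theorem \cite{Nevo}, \cite[Theorem 6.1]{LMS} says that averaging over a set of measure $v$ in ${\rm PSL}_2(\R)$ has norm $O(v^{-c})$ on the functions of mean zero on $\Gamma\backslash{\rm PSL}_2(\R)$, where $c=c(s)>0$. Decompose a function $F$ into level sets. If $|F|\le1$, and $F$ is supported on elements moving $o$ by at most $r$, then on the same space
\begin{equation}\label{nevo}
\|\text{convolution by }F\|\ll e^{(1-c)r}.
\end{equation}
Thickening points to balls gives $\#\{\gamma:d(x,\gamma y)\le r\}\ll e^r/g+e^{(1-c)r}$.

For a $\Gamma$-invariant function $F$ on $\HH\times\HH$, write $[F](x,y)=\sum_\gamma F(x,\gamma y)$. Put $\ell_*=\log^2g$. The last bound shows that for $0<\eta<1$,
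\begin{equation}\label{far}
\big[e^{-(1+\eta)d}\mathbf 1_{d>\ell_*}\big]\ll\frac1{g\eta}.
\end{equation}

\subsection{A smooth resolvent}
Let $E(r)$ be the Fourier transform of an even, nonnegative, smooth function of integral one, concentrated by dilation near $0$. Then $E$, as a function of $\lambda=1/4+r^2$, has negative derivative on an interval $[0,\lambda_*]$ covering the support of $\psi$, and it does not take the same values again for $\lambda>\lambda_*$. The operator $H=E(\sqrt{\Delta-1/4})$ has kernel $[\mathsf k]$, with $\mathsf k$ radial, smooth and compactly supported. Put $E_*=E(\tau)$, let $r(z)$ be the local inverse of $E$ near $E_*$, and define
\[
\sG=(H-z)^{-1},\qquad G=\sG+z^{-1}=z^{-1}H\sG .
\]
The operator $G$ has a smooth symmetric kernel.

Call a point \emph{thick} if no geodesic loop shorter than $s$ is based there. The trace and pre-trace formulae \cite{Bu}, with test functions of small support, give
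\begin{equation}\label{weyl}
\sum_j\frac1{(1+|r_j|)^4}\ll g\log\Big(2+\frac1{\sys X}\Big),\qquad\sum_j\frac{|\phi_j(x)|^2}{(1+|r_j|)^4}\ll1
\end{equation}
for the orthonormal eigenfunctions $\phi_j$ and thick $x$.

Let $G_\HH$ be the corresponding radial kernel on $\HH$. Shift the contour in the inverse Selberg transform past the pole at $\pm r(z)$. For $z$ near $E_*$ this gives
\begin{equation}\label{GH}
G_\HH(d;z)\ll e^{-d/2-cd\im z}\qquad(\im z\ge0).
\end{equation}
It also shows that $G_\HH$ continues analytically to a disc about $E_*$, where it is $O(e^{-d/2+Cd|\im z|})$. Its derivatives in $d$ obey the same bounds. We have $\im G_\HH(\cdot;E_*)=\pi\rho\varphi$, where $\rho>0$ is the density of states and $\varphi\ll(1+d)e^{-d/2}$ is the spherical function of parameter $\tau$. Lifting $G$ to $\HH\times\HH$, we set
\[
\delta G=G-G_\HH,\qquad\Tr\delta G=\int_X\delta G(x,x)\,dx .
\]

We shall use the weight
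\[
\omega=e^{-d}(1+d)^{-2}\mathbf 1_{d\le\ell_*},\qquad\Omega=[\omega],\qquad\K=L^2(\Gamma\backslash(\HH\times\HH),\omega).
\]
On $\mathcal G_s$ the kernel $\Omega$ is bounded and has bounded row integrals. For a kernel $F$ write $F_x=F(x,\cdot)$ and
\[
\se_F(x)=\Big(\int_\HH\omega(x,y)|F(x,y)|^2dy\Big)^{1/2},\qquad\sr_F(x)=\|F_x\|_{L^4(X)}.
\]
We write $\|F\|_p$ for the norm in $L^p(X\times X)$, and $|F|^2$ for the operator with kernel $|F(x,y)|^2$. If $F=cI+F'$ with $F'$ a kernel, then $|F|^2$ means $|c|^2I+|F'|^2$.

\section{Windows of polynomial width}\label{sec:poly}

\subsection{Moments of sums over loops}
A \emph{bouquet} is a conjugacy class of tuples $(\gamma_1,\dots,\gamma_j)\ne(1,\dots,1)$ in $\Gamma$. Its length is $\inf_x\sum d(x,\gamma_ix)$. The closed geodesics of the group it generates fill a simple closed geodesic or a subsurface with geodesic boundary, its \emph{carrier}. Several bouquets have a joint carrier, which consists of a multicurve and some components of its complement.

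Represent $m$ bouquets of length at most $q$ by geodesic loops based in their convex cores. As in \cite{MP,WX}, the multicurve then has length $O_m(q)$. By the isoperimetric inequality the chosen components have area $O_m(q)$, so the multicurve has $O_m(q)$ components. By the collar lemma, the interiors of the chosen components contain no closed geodesic shorter than $e^{-O(q)}$.

A \emph{statistic of range $q\geq2$ and size $B\geq1$} is a real function $\mathcal F(X)=\sum\Phi(\mathbf c)$, defined for all genera, with the following properties. The sum is over bouquets of length at most $q$, and $\Phi(\mathbf c)$ depends only on the isometry class of $\mathbf c$ in its carrier. Moreover, for every subsurface with geodesic boundary or simple closed geodesic $Y\subset X$,
\begin{equation}\label{stat}
|\mathcal F(X)|\le Bg\,\lambda(X),\qquad\sum_{\mathbf c\subset Y}|\Phi(\mathbf c)|\le e^q(1+|Y|)\lambda(Y),
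\end{equation}
where $\lambda(Y)=\log(2+1/\sys Y)$. Let $\Phi_0(\ell)$ be the sum of $\Phi$ over the bouquets carried by a simple geodesic of length $\ell$. Let $\mathcal F_\infty$ be the sum of $\Phi_0$ over a Poisson process of intensity
\[
d\nu=2\sinh^2(\ell/2)\,d\ell/\ell .
\]

\begin{prop}\label{poly}
For every $m\ge1$,
\[
\EW(\mathcal F^m)\ll_m(Bq^C)^m,\qquad\EW(\mathcal F^m)-\E(\mathcal F_\infty^m)\ll_m\frac{(Bq^C)^m}g .
\]
\end{prop}

\begin{proof}
Let $K$ be an integer of size $C_mq$, with $C_m$ large, and suppose that $g\ge K^C$. Expand $\mathcal F^m$ according to the joint carrier and apply Mirzakhani's integration formula \cite{Mir07}, integrating over the moduli of the chosen components as in \cite{HMT}. By \eqref{stat}, the tuples with a given carrier contribute at most $e^{O_m(q)}\prod\log^m(2+1/x_i)$, where the $x_i$ are the lengths of the curves. Let $j_1\ge j_2\ge\cdots$ be the absolute Euler characteristics of the components of the cut surface.

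If $j_1<2g-2-K$, the $j_i$ can be divided into two groups each with sum at least $K$. Then $\prod j_i!/(2g-2)!\le(K/g)^K$. There are at most $K^{CK}g^{O_m(q)}$ topological types, so by \eqref{crude} these terms total $O(K^{CK}g^{-K/2})$.

The other terms sum to $\sum_{a,b}\int V_{g-a,b}(\mathbf x)V_g^{-1}d\mu_{a,b}(\mathbf x)$. Here $a,|\mathbf x|\le K$, and the measures $\mu_{a,b}$ are independent of $g$, with total variation $O(K^{CK})$. So \eqref{exp} gives a polynomial $p$ of degree at most $K$ such that
\[
\EW(\mathcal F^m)=p(1/g)+O(g^{-K/4})\qquad(g\ge g_0:=K^C).
\]
Only nonseparating multicurves with no chosen component contribute to $p(0)$. As in \cite{MP}, they give $p(0)=\E(\mathcal F_\infty^m)$.

By \eqref{stat} and the bound for the systole, $u^mp(u)\ll_mB^m$ at all points $u=1/g$ with $g\ge g_0$. These points are $g_0^{-2}$-dense in $[0,1/g_0]$. Markov's inequality for polynomials shows that the same bound holds on the whole interval, and then that the $j$-th derivative is $O_m(B^mK^{Cj})$ there. Taylor's formula with $j=m$ and $j=m+1$ proves both claims for $g\geq g_0$. For $g<g_0$ they follow from \eqref{stat} and the bound on $p(0)$.
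\end{proof}

\subsection{Proof of Theorem \ref{var}}
Let $h$ be even, with $\widehat h$ supported in $[-q,q]$ and $|h(r)|\le B(1+|r|)^{-4}$ on $\R\cup[-i/2,i/2]$. By the trace formula, $\sum h(r_j)$ minus its Plancherel term is the sum over primitive unoriented closed geodesics of
\[
\Phi_h(\ell)=\sum_{j\ge1}\frac{\ell\,\widehat h(j\ell)}{\sinh(j\ell/2)}.
\]
By \eqref{weyl} and the standard count of closed geodesics \cite{Bu}, this is a statistic of range $O(q+\log B)$ and size $O(B)$. The cumulants of $\mathcal F_\infty$ are $\int\Phi_h^m\,d\nu$.

For $h=h_L:=f(L(r-\tau))+f(L(r+\tau))$, Lemmas 4.2 and 5.2 of \cite{R} give
\begin{equation}\label{cum}
\int\Phi_h^2\,d\nu=\GOE+O\Big(\frac{\log L}{L^2}\Big),\qquad\int|\Phi_h|^md\nu\ll L^{-m}\quad(m\ge3).
\end{equation}
Proposition~\ref{poly}, with $q\ll L$ and $B\ll e^{L/2}$, now gives (ii).

The test function $h^\psi$ of $N^\psi$ is a smooth function of $E(r)$ which vanishes near $E=0$, and its $j$-th derivative is $O(L^j)$. Let $q=g^\delta\ge L^2$. Jackson's theorem gives $h=E\,p(E)$, with $\deg p\le q$, such that $|h-h^\psi|\ll_Ag^{-A}|E|$ for all $A$. By \eqref{weyl} we may replace $h^\psi$ by $h$ in every moment. Now $B\ll1$ and $\widehat h(u)-\widehat h_L(u)\ll_AL^{-A}(1+|u|)^{-A}$, so \eqref{cum} holds for $h$. Taking $\delta=2c$ small proves (i). \qed

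This also proves Theorem~\ref{main} when $L=g^{o(1)}$. Indeed, separating the terms $j=1,2$ gives
\[
\int\Phi_h\,d\nu=h(i/2)+\tfrac14h(0)+O(\sup|\widehat h|)\ll1/L .
\]
Taking $\delta$ small in terms of $m$, we find that every moment converges to the Gaussian one.

\subsection{The resolvent at polynomial scales}
Define
\begin{gather*}
\Xi(x,y)=G(x,y;z)G(x,y;z')-[G_\HH(z)G_\HH(z')](x,y),\\
\xi(x)=\|\Xi_x\|_2,\qquad\iota(x)=\sum_{\gamma\ne1}e^{-2d(x,\gamma x)}.
\end{gather*}

\begin{lem}\label{init}
Let $\eta\asymp g^{-\delta}$, and let $z,z'$ be near $E_*$ with imaginary parts at least $\eta$. Write $\se=\se_{\delta G}$.

i) On $\mathcal G_s$, outside a set of measure $O_A(g^{-A})$,
\[
|\Tr\delta G|+\|\se\|_2+\|\xi\|_2+\|\iota\|_1\le\eta^{-C}.
\]

ii) If $\delta$ is smaller than an absolute constant, then the integrals over $\mathcal G_s$ of $\|\se\|_2^2$, $\|\xi\|_2^2$ and $\|\se\|_4^4+\|\xi\|_4^4$ are $O(\ell_*/\eta)$, $O(\eta^{-2})$ and $O(1)$ respectively.

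The same holds with $\ell_*$ doubled.
\end{lem}

\begin{proof}
Approximate $1/(z(E-z))$ on the range of $E$ by a polynomial $p$ of degree $\eta^{-2}$, with error $O(e^{-c/\eta})$, and replace $G$ by $Hp(H)$. On $\mathcal G_s$ this changes our quantities by $O_A(g^{-A})$. The new kernel on $\HH$ is supported in $d\ll\eta^{-2}$, and it is still $O(e^{-d/2-c\eta d})$. Truncate $\iota$ at $d=\ell_*$. Finally, restrict all integrations to thick points, which has no effect on $\mathcal G_s$.

By \eqref{weyl}, each of $\Tr\delta G$, $\int\iota$, $\int\se^{2j}$ and $\int\xi^{2j}$ ($j=1,2$) is now $O(\eta^{-C}g)$ on every surface. Each unfolds to an integral over $x\in X$ of a sum over nontrivial tuples which move $x$ by $O(\eta^{-2})$. In doing this, we write the indicator that $y$ is thick as $1-\frac12\sum_\alpha\mathbf 1(d(y,\alpha y)<s)$, summed over primitive $\alpha$, and we append $\alpha$ to the tuple. The terms in which all entries are powers of a primitive $\alpha$ with $d(x,\alpha x)<s$ cancel, and we discard them. In the others, the collar lemma shows that the injectivity radius at $x$ is at least $e^{-O(\eta^{-2})}$. So there are $e^{O(\eta^{-2})}$ tuples at $x$, and \eqref{stat} holds with $q\ll\eta^{-2}$ and $B\ll\eta^{-C}$. The first bound of Proposition~\ref{poly}, with $m$ large, gives (i).

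For (ii) we take $m=1$. It remains to bound $\int\Phi_0\,d\nu$, where $\Phi_0(\ell)$ is the same quantity computed on the cylinder $\langle\gamma\rangle\backslash\HH$ with core length $\ell$. In Fermi coordinates, $x=(u,0)$ and $y=(u',t)$ with $|t|\le\ell/2$, and
\[
\cosh d(\gamma^ix,y)=\cosh(u-u')+2\cosh u\cosh u'\sinh^2\tfrac{t-i\ell}2 .
\]
Thick points satisfy $\sinh(\ell/2)\cosh u\gg1$. Put $a_i=e^{-(1/2+c\eta)d(\gamma^ix,y)}$ and $\lambda=\log(2+1/\ell)$. Then
\[
a_*:=\sum_{i\ne0}a_i\ll\frac{\lambda\,e^{-c\eta\ell}e^{|t|/2}}{\sinh(\ell/2)\sqrt{\cosh u\cosh u'}},\qquad|\Xi|\ll a_0a_*+a_*^2 .
\]
The area element is $\cosh u'\,du'dt$. We have $\int du'/\cosh u'\ll\min(1,\ell)$ over thick points, and $\iint e^{|t|}a_0^2\,du'dt\ll(1+\ell+|u|)/\cosh u$. Hence
\[
\xi(x)^2\ll\int(a_0a_*+a_*^2)^2dy\ll\frac{\lambda^4(1+\ell+|u|)e^{-c\eta\ell}}{\sinh^2(\ell/2)\cosh^2u}.
\]
Since $\omega(\gamma^ix,y)\ll a_i^2$, the same integral restricted to $|t|\le\ell_*$ bounds $\se(x)^2$. So $\se(x)^2$ satisfies this bound with $1+\ell$ replaced by $\min(1+\ell,\ell_*)$.

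Now integrate over thick $x$, with area element $\ell\cosh u\,du$, and then against $\nu$. The three quantities in (ii) are bounded by the integrals over $\ell>0$ of $\lambda^4\ell_*e^{-c\eta\ell}$, $\lambda^4(1+\ell)e^{-c\eta\ell}$ and $\lambda^8(1+\ell)^2e^{-\ell}$.
\end{proof}

\section{Brownian motion on moduli space}\label{sec:BM}

\subsection{The process}
Tangent vectors to Teichm\"uller space are the real parts of holomorphic quadratic differentials, regarded as symmetric tensors. Their $L^2$ norm is a multiple of the Weil-Petersson norm. Let $(\mu_a)$ be an orthonormal basis. The reproducing kernel $\sum\mu_a(x)\otimes\mu_a(y)$ is the Poincar\'e series of the corresponding kernel on $\HH$. The latter is invariant, and it is $O(e^{-2d})$ together with its derivatives. Put $\beta=\sum|\mu_a|^2$ and $v=(\Delta+2)^{-1}\beta$.

Let $X_t$ be Brownian motion for this metric, started from $\PP$ and killed at its explosion time. Its heat kernel is symmetric, so
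\begin{equation}\label{dom}
\text{the law of $X_t$ is bounded above by }\PP .
\end{equation}

\begin{lem}\label{lift}
One can represent $X_t$ by hyperbolic metrics $\sg_t$ on a fixed surface, with a fixed area form, so that
\[
d\sg=\sum_a\mu_a\,dB_a+\mathsf b\,dt,\qquad\mathsf b=\tfrac18(\beta+2v)\sg-\tfrac14\nabla^2v,
\]
where the $B_a$ are independent Brownian motions. Until $X_t$ leaves $\mathcal G_s$ or $\sg_t$ differs from $\sg_0$ by a factor $2$, the uniform oscillation of $\sg_t$ over a subinterval of $[0,1]$ of length $u$ has $m$-th moment $O_m(gu^{m/2})$, for $m>2$.
\end{lem}

\begin{proof}
By \cite[\S2]{Wolf}, for each $\mu$ there is a path of hyperbolic metrics
\[
\sg+t\mu+\tfrac{t^2}8\big(|\mu|^2+2(\Delta+2)^{-1}|\mu|^2\big)\sg+O(t^3).
\]
By Ahlfors' lemma \cite{Ah}, it agrees with the Weil-Petersson geodesic to second order.

Choose a smooth family of metrics over Teichm\"uller space and evaluate it along $X_t$. Pull back by a stochastic flow of diffeomorphisms \cite{Ku} whose noise cancels the Lie derivatives in the differential of the family. The martingale part is then $\sum\mu_adB_a$. Apply It\^o's formula to the curvature and to functions on Teichm\"uller space. It shows that the drift differs from $\frac18(\beta+2v)\sg$ by a tensor which preserves curvature to first order and projects to zero. Such a tensor is a Lie derivative, as is $\nabla^2v$. So we can make the drift equal to $\mathsf b$ by adding a drift to the flow. The area form is constant, because $\frac12\operatorname{tr}\mathsf b=\beta/4$ cancels its It\^o correction.

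Before the stopping time, $\sg_t$ and $\nabla^{\sg_0}\sg_t$ satisfy It\^o equations at each point, with coefficients $O(1+|\nabla^{\sg_0}\sg_t|)$. The last claim follows from the inequalities of Burkholder-Davis-Gundy and Gronwall and the embedding $W^{1,m}\subset L^\infty$.
\end{proof}

The operators $H_t$ thus act on one Hilbert space. Let $V[\mu]$ be the derivative of $\mathsf k(d(x,y))$ in the direction $\mu$, and let $V_a$ be the periodization of $V[\mu_a]$. Then
\[
dH=\sum_aV_a\,dB_a+U\,dt .
\]
Here $U$ has bounded range, and $U(x,y)$ is linear in the reproducing kernel and in $v$ near $x$. The function $\sum_aV_a(x_1,x_2)V_a(x_3,x_4)$ is the periodization of its analogue $S_\HH$ on $\HH^4$. This is a smooth invariant function which vanishes unless $d(x_1,x_2)$ and $d(x_3,x_4)$ are bounded, and it is $O(e^{-2d(x_1,x_3)})$ together with its derivatives.

We write $F_\bullet$ for the pointwise square function $(\sum_a|F_a|^2)^{1/2}$. Schur's test gives
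\begin{equation}\label{QV}
|FV_\bullet F'|^2\ll|F|^2\,\Omega\,|F'|^2 .
\end{equation}

\begin{lem}\label{kappa}
The constant
\[
\kappa=\int_{\HH^3}S_\HH(o,x_2,x_3,x_4)\varphi(x_2,x_3)\varphi(x_4,o)\,dx_2dx_3dx_4
\]
is positive.
\end{lem}

\begin{proof}
Write the reproducing kernel as $\int_\HH\sum_{i=1,2}K_{u,i}\otimes K_{u,i}\,du$. In the disc model centered at $o$, the $K_{o,i}$ are multiples of the real and imaginary parts of $dw^2$. Also $\varphi(x,y)=\sum_m\phi_m(x)\overline{\phi_m(y)}$, where $\phi_m$ is an eigenfunction of angular momentum $m$. By invariance and unimodularity,
\[
\kappa=\sum_{i,m,m'}|\langle\phi_m,V[K_{o,i}]\phi_{m'}\rangle|^2 .
\]
Differentiate the relation $H\Delta=\Delta H$ in the direction $\mu=K_{o,i}$. Pair the result with bounded eigenfunctions of different eigenvalues, and let these coalesce. Since $\mu$ is integrable, we get
\[
\int\phi_1V[\mu]\phi_1=-\frac{dE}{d\lambda}\int\mu(\nabla\phi_1,\nabla\phi_1).
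\]
For $\mu=d\bar w^2$, the last integral is $\int(1-|w|^2)^2(\partial_w\phi_1)^2d^2w$. We may take $\phi_1=w\,a(|w|^2)$ with $a$ real, so this is not zero.
\end{proof}

\subsection{The equation for the resolvent}
Let $(\mathcal SF)(x_1,x_4)=\iint S_\HH\,F(x_2,x_3)\,dx_2dx_3$ and $U'=U+z^{-1}\sum V_a^2$. Let $U'_\HH$ be the invariant kernel obtained from $U'$ by using the reproducing kernel of $\HH$ throughout. Then
\begin{gather*}
\sum_aV_a\sG V_a-U=[\Sigma_z]+D,\\
\Sigma_z=\mathcal SG_\HH-U'_\HH,\qquad D=[\mathcal S\,\delta G]-(U'-[U'_\HH]).
\end{gather*}
The kernel $\Sigma_z$ is radial, smooth and $O(e^{-2d})$, and it is analytic in $z$ near $E_*$. Let $\Sigma_z(r)$ be its Selberg transform and put $\sigma(z)=\Sigma_z(r(z))$. Then
\begin{equation}\label{sigma}
\im\sigma(E_*)=\pi\rho\kappa>0 .
\end{equation}

Call a function \emph{regular} if it is analytic in a fixed disc about $E_*$ and is $O(g^2)$ there. Expanding at the pole gives
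\[
\sG[\Sigma_z]\sG=\sigma\sG^2+\sigma_1(z)\sG+\sigma_2,
\]
where $\sigma_1$ is bounded and analytic. By \eqref{weyl}, $\sigma_2$ is a regular multiple of the identity plus a regular kernel. Let $z_t$ solve $\dot z_t=-\sigma(z_t)$. It\^o's formula for $\sG=\sG_t(z_t)$ is
\begin{equation}\label{ito}
d\sG=-\sum_a\sG V_a\sG\,dB_a+(\sG D\sG+\sigma_1\sG+\sigma_2)\,dt .
\end{equation}

Terms of size $O(g^{-20})$ will be called \emph{negligible} and dropped. The part of $\mathcal S\,\delta G$ with $d>\ell_*/2$ is negligible. By Cauchy-Schwarz, and elliptic estimates for $v$,
\begin{equation}\label{D}
D=[\omega A]\quad\text{with}\quad|A(x,y)|\ll\sd(x):=\Omega\se_{\delta G}(x)+(\Delta+2)^{-1}\iota(x).
\end{equation}

\subsection{Removing the short paths}
By \S\ref{sec:poly} and a passage to subsequences, we may assume from now on that $g^\delta\le L=o(g)$ for some $\delta>0$. Set
\[
\zeta=g^{-\epsilon},\qquad T=\zeta^{C_0},\qquad\eta_t=1/L+T-t,\qquad n_t=g\eta_t\qquad(0\le t\le T).
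\]
We write $A\lap B$ for $A\ll\zeta^{-C}B$. These exponents $C$ will not depend on $C_0$, which is a much larger absolute constant. We then take $\epsilon$ so small that $T^{-C}\le L^{1/2}$ for all the absolute constants $C$ that occur. Note that $n_t\ge g/L\to\infty$.

We label the curve $z_t$ by its endpoint $z=z_T$. \emph{All resolvents at time $t$ are evaluated at $z_t$, and are regarded as analytic functions of $z$.} The rectangles
\[
\DD_t=\{z:|\re z-E_*|\le\min(n_t\eta_t,cT),\ |\im z-1/L|\le c\eta_t\}
\]
shrink as $t$ grows. For small $c$, \eqref{sigma} gives $\im z_t\asymp\eta_t$ and $z_t=E_*+O(T)$ on $\DD_t$.

Let $k=2\lceil100/\epsilon\rceil$ and $w=E_*+i\zeta$. Let $\Rem$ denote the operation of subtracting the Taylor polynomial of degree $k-1$ at $w$, and put
\[
P=\Rem G,\qquad R=\sG-P .
\]
For $|z-w|\le2\zeta$, the remainder of a regular function is negligible. So is that of $G_\HH$ at distances up to $2\ell_*$, by Cauchy's estimate on a disc of radius $1/\ell_*$. The same holds for their Taylor terms of order at least $k/2$. We write $Q$ for any Taylor term of $G$ whose order lies between $k/2$ and $k$.

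From now on $\omega$, $\Omega$ and $\K$ refer to the metric $\sg_0$. We use four norms, each with an associated exponent:
\[
\begin{array}{ll}
\|F\|_{(1)}=\|\se_F\|_2=\|F\|_\K,&\alpha_1=1/2,\\
\|F\|_{(2)}=\|\sr_F\|_4=\|F\|_4,&\alpha_2=1/2,\\
\|F\|_{(3)}=\|\se_F\|_4,&\alpha_3=1/4,\\
\|F\|_{(4)}=\|\sr_F\|_8,&\alpha_4=3/8.
\end{array}
\]

We condition on the following initial event: $X_0\in\mathcal G_{2s}$, and for all $z\in\DD_0$,
\begin{equation}\label{start}
\|P\|_{(1)},\|P\|_{(2)}\le\ell_*T^{-1/2},\qquad\|P\|_{(3)},\|P\|_{(4)}\le\ell_*,\qquad|\Tr\delta G|\le T^{-C}.
\end{equation}
This event has probability $1-O(s^2)-o(1)$. To see this, use Cauchy's formula to write $P$ as a combination of resolvents, with coefficients of bounded total mass, and apply Lemma~\ref{init} with $\eta\asymp T$. For the norms $(2)$ and $(4)$, $\Xi$ is bilinear in the two resolvents, and $[P_\HH^2]\ll1/(gT)$ by \eqref{far}. Uniformity in $z$ follows from Cauchy's formula on a larger rectangle.

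We say that condition (S) holds at time $t$ if $\sg_t$ and $\sg_0$ agree within a factor $1+T^{1/3}$, and
\[
|\Tr\delta G|+\|\delta G\|_\K+\|\xi\|_2+\|\iota\|_1\le\zeta^{-C}
\]
for all labels $z,z'$ within $\zeta/2$ of $w$. With probability $1-o(1)$, (S) holds for all $t\le T$. The first part follows from Lemma~\ref{lift}, and it keeps $X_t$ in $\mathcal G_s$. For the second, apply Lemma~\ref{init}(i) and \eqref{dom} on a grid of times and labels with $g^{O(1)}$ points. Then interpolate with Lemma~\ref{lift}, noting that all these quantities change by at most $g^{O(1)}$ times the change in the metric and labels.

Under (S), Cauchy's formula gives the following bounds, in which $R$ may be replaced by any Taylor term of $\sG$. The operator norm of $R$, its kernel and the $L^2$ norms of its rows are $\lap1$. Also
\begin{gather}
\|\delta G-P\|_{(1)}+\|\delta G-P\|_{(3)}\lap1,\qquad\|Q\|_{(i)}\lap1\quad(1\le i\le4),\label{slow}\\
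\Omega|R|^2\Omega\le\zeta^{-C}\Omega+Z\quad\text{with}\quad\|Z\|_2\lap1 .\label{slow2}
\end{gather}
The bounds for $\|Q\|_4$ and $Z$ use the estimate for $\xi$, which replaces the square of a kernel by the periodized square of its counterpart on $\HH$. They also use \eqref{GH}, \eqref{far}, and $\omega*e^{-(1+c\zeta)d}\ll e^{-(1+c\zeta)d}$. The norms $(3)$ and $(4)$ are obtained by interpolation with the pointwise bounds.

\section{The local law}\label{sec:law}

Let $t_*$ be the first time at which (S) fails, or at which one of the bounds
\begin{equation}\label{hyp}
\|P\|_{(i)}<n^\epsilon\eta^{-\alpha_i}\quad(i=1,2),\qquad\|P\|_{(i)}<n^{-2\epsilon}\eta^{-\alpha_i}\quad(i=3,4)
\end{equation}
fails for some $z\in\DD_t$. Here and below $\eta=\eta_t$ and $n=n_t$. All $o(\cdot)$ estimates are as $g\to\infty$, uniformly in $t$ and $z$.

\begin{prop}\label{law}
With probability $1-o(1)$ we have $t_*>T$. If $\eta_t\le T^2$ and $z\in\DD_t$, then for all $m$,
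\[
\E\|P_{t\wedge t_*}\|_{(i)}^m\ll_m\eta_t^{-m/2}\qquad(i=1,2).
\]
\end{prop}

The next three subsections are deterministic, and assume that $t\le t_*$.

\subsection{First bounds}
Write $\se=\se_{\delta G}$. By \eqref{slow} and \eqref{hyp},
\[
\|\se\|_2+\|\sd\|_2+\|\sd\|_\infty\ll n^\epsilon\eta^{-1/2}=o(g^{1/2}),\qquad\|\se\|_4+\|\sd\|_4\ll n^{-2\epsilon}\eta^{-1/4}.
\]
We use the identities $z_tG=HG-H/z_t$, $H\sG H=H+z_t^2G$ and $\sG\sG^*=\im\sG/\im z_t$. The first gives $|G(x,x)|\ll1+\se(x)$. The other two then give the first of the bounds
\begin{equation}\label{ward}
\|G_x\|_2^2+\|P_x\|_2^2\ll\frac{1+\se(x)}\eta,\qquad\sup_x\big(\|G_x\|_2+\|P_x\|_2\big)\ll\eta^{-5/8}.
\end{equation}
The second follows by local averaging, using the first identity again.

The norm of $GG^*$ from $L^{4/3}$ to $L^4$ is $\ll\eta^{-1}(\|P\|_4+\zeta^{-C})$. Hence
\begin{equation}\label{24}
\|P\|_{L^2\to L^4}\ll n^\epsilon\eta^{-3/4}.
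\end{equation}
For $A\in\K$, Cauchy-Schwarz gives $\|[\omega A]\|_\HS\ll\|A\|_\K$ and
\begin{equation}\label{loc}
\begin{gathered}
\|[\omega A]P\|_\HS\ll\|A\|_\K\sup_y\|P_y\|_2,\\
|(P[\omega A]P)(x,y)|\ll\|A\|_\K\,\sr_P(x)\sr_P(y).
\end{gathered}
\end{equation}
In the supremum, $y$ need only run over second coordinates of the support of $A$.

\subsection{Mixing}
Let each of $P_1,P_2$ be $P(z)$ or $\overline{P(z)}$ for some $z\in\DD_t$. Let $z_1,z_2$ be the corresponding points $z_t$ or $\bar z_t$. If they lie in the same half-plane, put $\theta_{12}=0$. If $\im z_1>0>\im z_2$, put
\[
\theta_{12}=\theta_{21}=\frac{2\pi i\rho}{z_1-z_2}.
\]
Define operators on $\K$ by
\[
\TT_{12}A=P_1[\omega A]P_2,\qquad\Pi A=\varphi\,\langle\varphi,A\rangle_\K/|X| .
\]

\begin{lem}\label{mix}
We have $\|\TT_{12}-\theta_{12}\Pi\|=o(1/\eta)$ and $\|\TT_{12}\|_\HS\ll\|P_1\|_4\|P_2\|_4$.
\end{lem}

\begin{proof}
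The kernel of $\TT_{12}$ is $P_1(x,y)P_2(x',y')$, which gives the second claim. By \eqref{ward} and \eqref{loc}, replacing $P_i$ by $G_i$ or $\sG_i$ changes $\TT_{12}$ by $\lap\eta^{-5/8}$ in norm. So we may use any of these three versions.

\emph{Reduction to bounded range.} Let $\mathcal B$ be the set where $\se>n^{-\epsilon}$ for one of the two parameters. Then $|\mathcal B|=o(1/\eta)$. The part of the kernel in which one of the four points lies in $\mathcal B$ has squared Hilbert-Schmidt norm
\[
\ll|\mathcal B|^{1/2}\|P_1\|_{(4)}^2\|P_2\|_{(4)}^2=o(\eta^{-2}).
\]
By Cauchy-Schwarz and \eqref{ward}, the rest has norm $O(1/\eta)$. On functions supported in $d>r$ it has norm $O(r^{-1/2}/\eta)$, since $\int_{d>r}\omega\ll1/r$. The same holds for $\theta_{12}\Pi$.

It therefore suffices to consider $a=\omega A$ supported in $d\le r$, with $r$ fixed and $\|A\|_\K\le1$. Only bounded distances will matter, and on these $\sg_0$ and $\sg_t$ agree up to $o(1)$, so we use $\sg_t$. For each value $u$ of the distance, $a$ is a function $a_u$ on the unit tangent bundle $\Gamma\backslash{\rm PSL}_2(\R)$. We treat separately the case that every $a_u$ is constant and the case that every $a_u$ has mean zero.

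\emph{The radial case.} Here $[a]$ is a function of $\Delta$. Its transform satisfies $\widehat a(\tau)=\langle\varphi,A\rangle/|X|$ and $|\widehat a(r')-\widehat a(\tau)|\ll_rg^{-1/2}|E(r')-E_*|$. With \eqref{ward}, this gives
\[
G_1[a]G_2=\widehat a(\tau)G_1G_2+o(1/\eta)
\]
in $\K$. So we must show that $G_1G_2=\theta_{12}\varphi+o(g^{1/2}/\eta)$. Now
\[
G_1G_2=\frac{G_1-G_2}{z_1-z_2}+\frac{G_1}{z_2}+\frac{G_2}{z_1},
\]
and $G_i$ is within $o(g^{1/2})$ of $G_\HH(E_*)$ or of its conjugate. This proves the claim if $|z_1-z_2|\ge c'\eta$, for any fixed $c'>0$. Otherwise, move $z_2$ within the image of $\DD_t$ by $O(c'\eta)$ so that this inequality holds. By the resolvent identity and \eqref{ward}, $G_1G_2$ changes by $O(c'g^{1/2}/\eta)$, and $c'$ is arbitrary.

\emph{The mean zero case.} Here $\Pi A=0$. By the first step, we may set $a$ to zero when an endpoint lies in $\mathcal B$. Since $|\mathcal B|=o(g)$, this creates a radial component of norm only $o(1)$. We may also test against a unit vector $A'$ whose support avoids $\mathcal B$.

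Let $M$ be large and fixed. Choose an even function $\chi$, real on $\R\cup i\R$, with $\chi(\tau)=1$, compactly supported Fourier transform, and $\int_0^\infty\chi(r')^2r'dr'\ll1/M$. Regard it as an operator. Then $|1-\chi|\ll_M|H-E_*|$. Insert $\chi+(1-\chi)$ between $\sG_1$ and $[a]$, and use \eqref{loc}. We obtain
\[
|\langle A',\sG_1[a]\sG_2\rangle|\ll\eta^{-1/2}\|\chi[a]\sG_2\|_\HS+o(1/\eta).
\]
Moreover,
\[
\eta\|\chi[a]\sG_2\|_\HS^2\asymp\big|\Tr\big([a]^*\chi^2[a]\im\sG_2\big)\big| .
\]
The operator $[a]^*\chi^2[a]$ has bounded range, and its kernel avoids $\mathcal B$. So Schur's test lets us replace $\im\sG_2$ by $\pm\pi\rho\varphi$, with error $o(1)$. The result is a bounded quadratic form in $a$, so we may now drop the small radial component.

What remains is an integral over $u,u'\le r$ of terms $\langle a_u,a_{u'}*F_{u,u'}\rangle$. The function $F_{u,u'}$ is the product of the kernel of $\chi^2$ and a translate of $\varphi$. Hence $F_{u,u'}\ll_rM^{-1}(1+d)^2e^{-d}$. Applying \eqref{nevo} to each shell of unit width bounds the integral by $O_r(1/M)$. Let $M\to\infty$.
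\end{proof}

Let $u\ge0$ be a function on $X$. Apply the lemma to the local operator $HuH$, and use $z_t^2G=H\sG H-H$. This gives
\begin{equation}\label{scalar}
\big\||P|^2u\big\|_2\le o(\eta^{-1})\|u\|_2+O(g^{-1/2}\eta^{-1})\|u\|_1 .
\end{equation}

\subsection{The equation for $P$}
Apply $\Rem$ to \eqref{ito}, and write the result as
\begin{equation}\label{dP}
dP=-\sum_a(PV_aP+\Er_a)\,dB_a+(PDP+\Er)\,dt .
\end{equation}

\begin{lem}\label{coef}
The following bounds hold.

i) For all $i$, $\|\Er_\bullet\|_{(i)}\lap\eta^{-\alpha_i-3/8}$ and $\|\Er\|_{(i)}\lap\eta^{-\alpha_i-7/8}$.

ii) For $i=2,4$, $\|PDP\|_{(i)}\le o(\eta^{-1})\|P\|_{(i)}$ and
\[
\|PV_\bullet P\|_{(i)}^2\le o(\eta^{-1})\|P\|_{(i)}^2+O(g^{2\alpha_i-1}\eta^{-2}).
\]

iii) For $i=1,3$, $\|PV_\bullet P\|_{(i)}\ll\|P\|_{(i+1)}^2$. Also
\[
\|PDP\|_{(1)}\le o(\eta^{-1})\|\sd\|_2,\qquad\|PDP\|_{(3)}\ll\|\sd\|_2\|P\|_{(4)}^2 .
\]

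iv) For $A\in\K$, $\|P[\omega A]P\|_4\le o(\eta^{-1})\|A\|_\K$.
\end{lem}

\begin{proof}
i) If the product of two Taylor terms has degree at least $k$, one of them has order at least $k/2$. So $\Er_a$ is a sum of $O(1)$ terms $R'V_aF$ and $FV_aR'$, where $F$ is $P$ or some $Q$, and $R'$ is $R$ or a Taylor term. We bound these with \eqref{QV}.

The operator $|R'|^2$ has norm $\lap1$ on every $L^p$. This gives $\|\Er_\bullet\|_{(i)}\lap\eta^{-\alpha_i}$ for $i=2,4$. By \eqref{slow2},
\[
\|\Er_\bullet\|_{(1)}^2\lap\max_F\big(\|F\|_{(1)}^2+\|F\|_{(2)}^2\big)\lap\eta^{-1}.
\]
By \eqref{ward}, $\sup\Er_\bullet\lap\eta^{-5/8}$. Interpolation then gives $\|\Er_\bullet\|_{(3)}\lap\eta^{-9/16}$.

The drift $\Er$ consists of $RD\sG+PDR$, the negative of the Taylor polynomial of $\sG D\sG$, and $\Rem(\sigma_1\sG)$. Each of our four norms of $F$ is
\[
\ll\|F\|_\HS+\sup_x\|F_x\|_2+\sup|F|.
\]
For $RD\sG+PDR$ this is $\lap\eta^{-1/2}\eta^{-5/8}$, by \eqref{D}, \eqref{ward} and \eqref{loc}. For the Taylor polynomial it is $\lap1$, by (S) and Cauchy's formula. Finally, $\Rem(\sigma_1\sG)$ is a bounded combination of $P$ and terms $Q$.

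ii) By \eqref{D} and \eqref{24},
\[
\sr_{PDP}(x)\ll\|P\|_{L^2\to L^4}\|\sd\|_4\,\sr_P(x)\ll n^{-\epsilon}\eta^{-1}\sr_P(x).
\]
By \eqref{QV}, and \eqref{scalar} with $u=\Omega|P_x|^2$,
\[
\sr_{PV_\bullet P}(x)^2\le o(\eta^{-1})\sr_P(x)^2+O(g^{-1/2}\eta^{-2})(1+\se(x)).
\]
Take norms in $L^2$ and $L^4$, noting that $\|1+\se\|_p\ll g^{1/p}$ for $p=2,4$.

iii) By \eqref{QV}, $(PV_\bullet P)(x,y)\ll\sr_P(x)\sr_P(y)$, which gives the first bound. The second is Lemma~\ref{mix} with $\theta_{12}=0$, and the third follows from \eqref{loc}.

iv) Let $\|A\|_\K=1$ and $F=[\omega A]$. By Lemma~\ref{mix},
\[
\|\sG F\sG\|_\HS^2\asymp\eta^{-2}\Tr(F^*\im\sG\,F\im\sG)\ll\eta^{-3},
\]
and so $\|PFP\|_2\ll\eta^{-3/2}$. By \eqref{loc}, $\|PFP\|_8\ll\|P\|_{(4)}^2=o(\eta^{-3/4})$. Now use $\|\cdot\|_4\le\|\cdot\|_2^{1/3}\|\cdot\|_8^{2/3}$.
\end{proof}

\subsection{Proof of Proposition \ref{law}}
Our four norms are iterated $L^p$ norms with all exponents at least $2$. For such a norm, the Burkholder-Davis-Gundy inequality bounds the $m$-th moment of $\sup_t\|\int\sum F_a\,dB_a\|$ by a constant times that of $(\int\|F_\bullet\|^2dt)^{1/2}$. The constant depends only on $m$ and the exponents.

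For $z\in\DD_t$, let $M_i(t)$ be the $L^m$ norm, in probability, of $\sup_{u\le t\wedge t_*}\|P_u\|_{(i)}$. By Lemma~\ref{coef}(i), the terms $\Er_a$ and $\Er$ in \eqref{dP} contribute $O(\eta_t^{-\alpha_i+1/10})$ to $M_i(t)$. For $i=2,4$, part (ii) gives
\begin{multline*}
M_i(t)\ll M_i(0)+\eta_t^{-\alpha_i+1/10}+g^{\alpha_i-1/2}\eta_t^{-1/2}\\
+o(1)\int_0^t\frac{M_i(u)}{\eta_u}du+o(1)\Big(\int_0^t\frac{M_i(u)^2}{\eta_u}du\Big)^{1/2}.
\end{multline*}
If $\phi$ is a positive combination of fixed negative powers of $\eta$, then $\int_0^t\phi^j/\eta\ll\phi(t)^j$ for $j=1,2$. So the last two terms can be absorbed in $\sup M_i/\phi$. Put $\Lambda=1+\ell_*(\eta/T)^{1/8}$. With \eqref{start} we get
\[
M_2\ll\Lambda\eta^{-1/2},\qquad M_4\ll\eta^{-3/8}(n^{-1/8}+\eta^{1/10})
\]
for every $m$.

Insert these bounds into part (iii), and use $\|\sd\|_2\ll\|P\|_{(1)}+\zeta^{-C}$ and H\"older's inequality. The same argument gives, first for $i=1$ and then for $i=3$,
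\[
M_1\ll\Lambda^2\eta^{-1/2},\qquad M_3\ll\eta^{-1/4}(\Lambda^2n^{-1/4}+\eta^{1/10}).
\]
If $\eta\le T^2$, then $\Lambda\ll1$, which proves the moment bounds. Otherwise $n\ge g^{1/2}$. In either case, each $M_i$ is smaller than the corresponding bound in \eqref{hyp} by a factor $O(n^{-\epsilon/2})$.

It remains to pass to all $z$. On a dyadic range of $\eta$, cover $\DD_t$ by a grid of mesh $\eta/n$, which has $O(n^3)$ points. By \eqref{ward},
\[
|\partial_zP(x,y)|\ll\eta^{-1}(1+\se(x))^{1/2}(1+\se(y))^{1/2},
\]
so $\|\partial_zP\|_{(i)}\ll g^{\alpha_i}/\eta$. Across one mesh the norms therefore change by $O(n^{-1/2}\eta^{-\alpha_i})$. Thus if \eqref{hyp} fails at time $t_*$, half of one of its bounds is reached at a grid point. By Markov's inequality this has probability $O(n^{3-\epsilon m/2})$. Take $m$ large and sum over dyadic $n\gg g/L$. \qed

\section{The quadratic variation}\label{sec:pair}

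Let $S$ be the function $S_\HH$ for the metric $\sg_0$, set to zero when $d(x_1,x_3)>\ell_*/4$. Let $W$ be $S$ with its arguments permuted. The integral of $|W|$ over any two variables is $O(\omega)$ as a function of the other two. So for each pairing $\varpi=ij|kl$ of the arguments, $W$ defines a bounded bilinear form on $\K$, and hence a bounded operator $W^\varpi$. Put
\[
w_\varpi=\langle\varphi,W^\varpi\varphi\rangle/|X|,
\]
and define $s_\varpi$ likewise for $S$. Since the kernels $V_a$ are symmetric,
\[
s_{13|24}=s_{14|23}=\kappa+o(1).
\]

The function $S_\HH$ is a continuous function of mutual distances, and $e^{-2d}$ decays faster than $\omega$. So under (S), using $\sg_t$ in place of $\sg_0$ changes these operators by $o(1)$ in norm, apart from a negligible tail. We make this replacement without further comment.

With $P_1,P_2$ as in Lemma~\ref{mix}, let
\[
\mathcal A_W=\int_{\Gamma\backslash\HH^4}W(\mathbf x)P_1(x_1,x_2)P_2(x_3,x_4)\,d\mathbf x .
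\]
In this section, error terms are measured in $L^1$ of the event $t\le t_*$.

\begin{prop}\label{pair}
If $\eta_t\le T^3$, then
\[
\mathcal A_W=(w_{13|24}+w_{14|23})\,\theta_{12}+o(1/\eta_t).
\]
\end{prop}

\begin{proof}
Start at the time $t_0$ at which $\eta=T^2$, so that the moment bounds of Proposition~\ref{law} apply throughout. By \eqref{sigma} and the equation for $z_t$,
\begin{equation}\label{ric}
\dot\theta_{12}=(\kappa+o(1))\,\theta_{12}^2 .
\end{equation}

We first evaluate, for four kernels $P_i$ of the same kind,
\[
\mathcal C=\iint W(\mathbf x)\prod_{i=1}^4P_i(x_i,y_i)\,S(\mathbf y)\,d\mathbf x\,d\mathbf y .
\]
By H\"older's inequality this multilinear form is $O(\prod\|P_i\|_4)$. Apply It\^o's formula and Lemma~\ref{coef}.

By parts (i) and (ii), the drifts of the $P_i$, and the cross variations involving some $\Er_a$, contribute $o(\eta^{-3})\,dt$. The martingale part has quadratic variation $o(\eta^{-5})\,dt$. This follows from (i) and (iv), because for a linear functional $\Theta$ the sum $\sum_a|\Theta(V_a)|^2$ is the supremum of $|\Theta([V[\mu]])|^2$ over complex combinations $\mu$ of the $\mu_a$ of norm one, and $[V[\mu]]=[\omega A]$ with $\|A\|_\K\ll1$.

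There remain the main cross variations. For $\varpi=ij|kl$, that of $P_i$ and $P_j$ contributes
\[
\Tr_\K\big(W^\varpi\,\TT_{ij}\,S^{13|24}\,\TT_{ij}\,S^\varpi\,\TT_{kl}\big)\,dt .
\]
Replace each $\TT$ in turn by $\theta\Pi$, using the operator norm bound of Lemma~\ref{mix} for the difference and Hilbert-Schmidt norms for the other two factors. The trace becomes
\[
\kappa\,w_\varpi s_\varpi\,\theta_{ij}^2\theta_{kl}+o(\eta^{-3}).
\]
Sum over the six pairs and integrate, using \eqref{ric}. This gives
\begin{equation}\label{C}
\mathcal C=\sum_{\varpi=ij|kl}w_\varpi s_\varpi\,\theta_{ij}\theta_{kl}+o(\eta_t^{-2})+O(\eta_{t_0}^{-2}),
\end{equation}
the sum being over the three pairings.

Now apply It\^o's formula to $\mathcal A_W$, which is $O(\|P_1\|_\K\|P_2\|_\K)$. By Lemma~\ref{coef}(i) and (iii), the drifts and the cross variations involving some $\Er_a$ contribute $o(\eta^{-2})\,dt$. Lemma~\ref{mix} gives $\|P_iV[\mu]P_i\|_\K=o(1/\eta)$ for $\mu$ of norm one, so the martingale part has quadratic variation $o(\eta^{-3})\,dt$. The main cross variation is $\mathcal C\,dt$, formed with the kernels $P_1,P_1,P_2,P_2$. Since $\theta_{11}=0$, the main term of \eqref{C} is then
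\[
(\kappa+o(1))(w_{13|24}+w_{14|23})\,\theta_{12}^2 .
\]
Integrate with \eqref{ric}. The initial value and the last term of \eqref{C} contribute $O(1/\eta_{t_0})$, which is $o(1/\eta_t)$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:end}

We work with $X_T$, on the event $t_*>T$.

\subsection{Reduction to a contour integral}
Put
\[
F(z)=f(L(r(z)-\tau)),\qquad K=\min(n_T,1/T)^{1/2},
\]
so that $K\ge n_T^c$ for some $c>0$. Let $J=\{x+i/L:|x-E_*|\le K/L\}$. Between $J$ and $\bar J$ we have $F(z)\ll_A(1+L|z-E_*|)^{-A}$. We claim that
\begin{equation}\label{contour}
N^\psi-\bar N^\psi=\frac1\pi\im\int_JF(z)\Tr\delta G(z)\,dz+o(1).
\end{equation}

Since $|G(x,x)|\ll1+\se(x)$, we have $\Tr G\ll g$ on $\DD_T$. Take the imaginary part at $E_*+i/L$. It shows that for $1\le u\ll L$, at most $O(n_Tu^2)$ eigenvalues of $H$ lie within $u/L$ of $E_*$. So those at a distance greater than $K/L$ contribute $O_A(n_TK^{-A})$ to $N^\psi$.

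For the others, apply Cauchy's theorem to the rectangle bounded by $J$ and $\bar J$. Move its vertical sides by at most $1/L$, so that they stay at a distance $\gg1/(gK^2)$ from the spectrum. On them, the resolvent identity gives $\Tr G\ll g(n_TK)^C$, so they contribute $o(1)$. The same argument applies to the Plancherel measure, and \eqref{contour} follows.

\subsection{The martingale}
Let $\mathsf U_t(z)=-\log\det(1-H_t/z_t)$. Its derivative with respect to $z_t$ is $\Tr G$. By It\^o's formula,
\[
d\mathsf U=-\sum_a\Tr(V_a\sG)\,dB_a+\Big(\frac12\sum_a\Tr(V_a\sG V_a\sG)-\Tr(U\sG)-\sigma\Tr G\Big)dt .
\]
Substitute $G=G_\HH+\delta G$. Up to a regular function, the drift is
\[
\tfrac12\langle\delta G,\mathcal S\delta G\rangle-\langle U'-U'_\HH,\delta G\rangle+\Tr\big(([\Sigma_z]-\sigma)G\big),
\]
where the brackets denote the bilinear pairing on $\Gamma\backslash(\HH\times\HH)$. The last term is itself regular, by the definition of $\sigma$. So (S) and \eqref{slow} give
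\[
d\Rem\mathsf U=-\sum_a\Tr(V_aP)\,dB_a+\Big(\tfrac12\langle P,\mathcal SP\rangle+O(\zeta^{-C}\eta^{-1/2})\Big)dt .
\]
By Proposition~\ref{pair} with $\theta_{12}=0$, this drift is $o(1/\eta_t)$ in $L^1$ when $\eta_t\le T^3$. At earlier times it is $\lap1/\eta_t$.

The function $\Tr G-\Tr\delta G$ is regular. Hence (S) and \eqref{start} give, on $J$,
\[
\partial_z\Rem\mathsf U_T=\Tr\delta G+O(\zeta^{-C}),\qquad\partial_z\Rem\mathsf U_0\ll T^{-C}.
\]
We have $\int_J|F|\ll1/L$, and $\DD_t$ contains a disc of radius $c'\eta_t$ about each point of $J$. By Cauchy's estimate, the contribution of the drift to \eqref{contour} is therefore
\[
\frac1L\int_0^To(\eta_t^{-2})\,dt+O\Big(\frac{\zeta^{-C}}{LT^3}\Big)=o(1).
\]
Thus $N^\psi-\bar N^\psi=\mathsf M_T+o(1)$ in probability, where $\mathsf M$ is the continuous martingale
\[
\mathsf M_t=-\frac1\pi\sum_a\int_0^{t\wedge t_*}\im\Big(\int_JF(z)\,\partial_z\Tr(V_aP)\,dz\Big)dB_a .
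\]

\subsection{The variance}
The sum $\sum_a\Tr(V_aP_1)\Tr(V_aP_2)$ is $\mathcal A_S$. By Proposition~\ref{pair}, when $\eta_t\le T^3$ it equals $2\kappa\theta_{12}+o(1/\eta_t)$. At earlier times it is $\lap1/\eta_t$.

Use $(\im Z)^2=\frac12(|Z|^2-\re Z^2)$. Only the pairs $P(z),\overline{P(z')}$ have $\theta_{12}\ne0$. By Cauchy's estimate in both variables, the errors and the earlier times contribute $o(1)$ to $\langle\mathsf M\rangle_T$. By \eqref{ric}, $\kappa\theta_{12}\,dt$ may be replaced by $d\log\theta_{12}$, whose integral has lower endpoint contributing $O(L^{-2}T^{-6})$. Hence, in probability,
\[
\langle\mathsf M\rangle_T=-\frac1{\pi^2}\int_J\int_J\frac{F(z)\overline{F(z')}}{(z-\bar z')^2}\,dz\,d\bar z'+o(1).
\]
Rescale by $L$, and use $-Z^{-2}=\int_0^\infty xe^{ixZ}dx$ for $\im Z>0$. The double integral is invariant under real dilations and $f$ is even, so the right side tends to
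\[
\frac1{\pi^2}\int_0^\infty x\,|2\pi\widehat f(x)|^2dx=\GOE .
\]
By the central limit theorem for continuous martingales, $\mathsf M_T$ converges in distribution to the centered Gaussian with this variance.

The event on which we have worked has probability $1-O(s^2)-o(1)$. By \eqref{dom}, the conditional law of $X_T$ on it is within $O(s^2)+o(1)$ of $\PP$ in total variation. Letting $g\to\infty$ and then $s\to0$ proves Theorem~\ref{main}. \qed

\end{document}
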